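\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,enumitem}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\bE}{\mathbf{E}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}
\newtheorem{cor-intro}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
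\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{para}[lemma]{}
\numberwithin{equation}{lemma}

\title[Gluing and semi-ampleness in positive characteristic]
{Gluing and semi-ampleness for semi-log canonical pairs in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that in characteristic $p>0$ the log canonical divisor of a projective
semi-log canonical pair is semi-ample if its pullback to the normalization is,
and that Koll\'ar's gluing theorem for stable pairs holds. Over $\overline{\F}_p$
both results are unconditional, in every dimension and for every $p$. Over other
algebraically closed fields we assume that the normalization has a log resolution,
which is automatic in dimension at most $3$. The proof does not use the minimal
model program. It relies on the Cartier operator on the Rees algebra of two
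valuations, and on bounds for iterated residues at all places of a finitely
generated field.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

It is an old problem to decide which properties of a line bundle can be tested on
the normalization of a variety. Ampleness can. Semi-ampleness cannot, as a line
bundle of degree zero and infinite order on a nodal cubic shows. One expects better
behaviour from the log canonical divisor of a semi-log canonical (slc) pair. This
matters because such pairs occur as boundary divisors in inductive approaches to
the abundance conjecture, and as limits in the moduli theory of stable varieties.

In characteristic zero, Koll\'ar's gluing theorem \cite[Theorem 5.13]{Kol13}
describes which log canonical (lc) pairs are normalizations of stable pairs, and
Fujino--Gongyo \cite{FG14} and Hacon--Xu \cite{HX16} proved that semi-ampleness of
the log canonical divisor descends from the normalization. The proofs use the
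minimal model program, vanishing theorems, and the finiteness of pluricanonical
representations. In characteristic $p$, surfaces were treated by Tanaka \cite{Tan16}
and Posva \cite{Pos21a,Pos21b}. For threefolds and $p>5$, gluing is due to Posva
\cite{Pos21a}, and abundance for slc pairs is treated by Qin \cite{Qin26}. These
works depend on birational geometry in dimension at most $3$, and to our knowledge
both statements were open in higher dimension. The purpose of this paper is to give
an argument which depends neither on the dimension nor on $p$.

Let $k$ be an algebraically closed field of characteristic $p>0$. Boundaries have
rational coefficients, and normal schemes need not be connected. For an lc pair over
$k$ we consider the condition
\begin{enumerate}
\item[(H)] $k=\overline{\F}_p$, or the pair has a log resolution.
\end{enumerate}
It holds in dimension at most $3$ by Cossart--Piltant \cite{CP}. Our results are the
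following.

\begin{theorem}\label{thm:A}
Let $(X_0,\Delta_0)$ be a projective slc pair over $k$ whose normalization
$(X,D+\Delta)$ satisfies {\rm (H)}. Then $K_{X_0}+\Delta_0$ is semi-ample if and
only if $K_X+D+\Delta$ is semi-ample.
\end{theorem}

\begin{theorem}\label{thm:B}
Let $(X,D+\Delta)$ be a projective lc pair of pure dimension over $k$ satisfying
{\rm (H)}, with $D$ reduced, $\Delta\ge 0$, and $K_X+D+\Delta$ ample. Let $\tau$ be
an involution of the normalization $D^n$ which preserves $\Diff_{D^n}\Delta$ and is
not the identity on any component. Then there is a unique projective slc pair
$(X_0,\Delta_0)$ with $K_{X_0}+\Delta_0$ ample which has normalization
$(X,D+\Delta)$, conductor $D$, and gluing involution $\tau$.
\end{theorem}

Recall from \cite[Chapter 5]{Kol13} that $(X_0,\Delta_0)$ is slc if $X_0$ is $S_2$
with at worst nodes in codimension one, $\Delta_0\geq 0$ has no component in the
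singular locus, $K_{X_0}+\Delta_0$ is $\Q$-Cartier, and $(X,D+\Delta)$ is lc. Here
$X$ is the normalization, $D$ is the conductor, and $\Delta$ is the preimage of
$\Delta_0$. Since nefness can be tested on the normalization, Theorem \ref{thm:A}
has the following consequence.

\begin{cor-intro}
Assume $k=\overline{\F}_p$ or $d\le 3$. Then the abundance conjecture for projective
lc pairs of dimension $d$ over $k$ is equivalent to the abundance conjecture for
projective slc pairs of dimension $d$ over $k$.
\end{cor-intro}

We have not removed (H) when $k\neq\overline{\F}_p$ and the dimension is at least
$4$. It concerns only the given pair, and it enters only through Lemma
\ref{lem:vertical}. Resolution of singularities in large, and even in arbitrary,
characteristic has recently been announced, see \cite{JS26}. We do not use these
announcements.

\subsection*{Construction of invariant sections}
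Both theorems follow from a statement about section rings.

\begin{theorem}\label{thm:C}
Let $(X,D+\Delta)$ be a projective lc pair over $k$ satisfying {\rm (H)}, with $D$
reduced, $\Delta\geq 0$, and $K_X+D+\Delta$ semi-ample. Let $\tau$ be an involution
of $(D^n,\Diff_{D^n}\Delta)$. For sufficiently divisible $m$, the ring
\[R=\bigoplus_{j\ge0}H^0\big(X,jm(K_X+D+\Delta)\big)\]
is finite over the subring $R^\tau$ of sections whose residue on $D^n$ is
$\tau$-invariant.
\end{theorem}

Following Koll\'ar and Hacon--Xu, we show that $\tau$ generates a finite equivalence
relation on $\Spec R$. Starting from a pluricanonical form, take residues along lc
places until none is left. The result is a field with a pluricanonical form, which we
call a source, after \cite[\S4.5]{Kol13}. The first step is that over a henselian base
all sources are isomorphic (Theorem \ref{thm:source}). To compare two lc places we
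use their Rees algebra in two variables, a device familiar from K-stability
\cite{ABHX}. We do not know that it is noetherian. However, it is preserved by the
Cartier operator, and this forces one of its localizations to be a normal crossing of
the two places.

It follows that, generically along an lc centre, all points of an equivalence class
are defined over one finitely generated field, and that their coordinates are
iterated residues. The second step is to bound these residues at every place of that
field, including the places which are non-trivial on the constants. Only finitely
many elements satisfy such bounds. This replaces the finiteness of pluricanonical
representations. Integrality at all places of a finitely generated field is also
used by Merici--R\"ulling--Saito \cite{MRS26}, to prove the quasi-unipotence of
birational automorphisms on $H^i(X,\cO_X)$.

The relation between log discrepancies and $p^{-e}$-linear maps goes back to
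Hara--Watanabe \cite{HW02}, and was extended to real valuations by Canton
\cite{Can17}. Our definition of the log discrepancy of a real valuation is a form of
Temkin's K\"ahler seminorm \cite{Tem16}.

\section{Recollection}

We fix an even integer $m>0$. The letter $q$ always denotes $p^e$. Valuations are
real-valued and additive unless we say otherwise.

\begin{para}\label{para:forms}
A \emph{base} is a finitely generated $\F_p$-algebra, or a local ring which is
ind-\'etale over one. Bases are excellent. For a base $B$, a \emph{$B$-field} is a
residue field $K$ of a $B$-scheme of finite type. It is separable algebraic over a
finitely generated field. So its $p$-bases $z_1,\dots,z_n$ are its separating
transcendence bases over $\F_p$. We call
$\theta=\dlog z_1\wedge\dots\wedge\dlog z_n$ a \emph{logarithmic form}. A
\emph{pluriform} is a non-zero element $\omega\in(\Omega^n_{K/\F_p})^{\otimes m}$.

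A valuation of $K$ is \emph{over $B$} if it is non-negative on $B$. A \emph{place} is
a valuation $E$ over $B$ with value group $\Z$ whose residue field $\kappa(E)$ has
transcendence degree $n-1$. The places are the orders of vanishing along prime
divisors on normal models of $K$ of finite type over $B$. For any valuation $W$ put
\[A_\omega(W)=\tfrac1m\sup_\theta W(\omega/\theta^m),\]
where $\theta$ runs through the logarithmic forms.

We say that $\theta$ is \emph{adapted} to a place $E$ if $z_1$ is a uniformizer and
$z_2,\dots,z_n$ lift a $p$-basis of $\kappa(E)$. Then $\theta$ generates the
$\cO_E$-module of $n$-forms with at most a simple pole. This module contains all
logarithmic forms, so the supremum is attained at $\theta$. Hence, if
$\dv\omega=-m\Gamma$ on a normal model $X$, then $A_\omega(E)$ is the usual log
discrepancy of $(X,\Gamma)$.

We say that $\omega$ is \emph{lc over $B$} if $A_\omega(E)\ge0$ for all places $E$.
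A place with $A_\omega(E)=0$ is an \emph{lc place}. For such a place write
$\omega=a\theta^m$ with $\theta$ adapted. The residue
\[\Res_E\omega=\bar a\,(\dlog\bar z_2\wedge\dots\wedge\dlog\bar z_n)^m\]
is a well-defined pluriform on $\kappa(E)$.
\end{para}

\begin{defn}
An \emph{lc flag} of $\omega$ over $B$ is a sequence $\bE=(E_1,\dots,E_r)$, $r\ge0$,
where $E_1$ is an lc place of $\omega$, $E_2$ is an lc place of $\Res_{E_1}\omega$,
and so on. Its \emph{residue} is the resulting pair $(\kappa(\bE),\Res_\bE\omega)$.
A residue which has no lc place is called a \emph{source} of $\omega$ over $B$. An
isomorphism of residues is an isomorphism of $B$-algebras which respects the
pluriforms.
\end{defn}

\begin{para}\label{para:bc}
Let $B\to B'$ be an ind-\'etale map of bases such that $K'=K\otimes_BB'$ is a field.
Valuation rings stay valuation rings, with the same value group, under local
ind-\'etale extensions, and adapted forms stay adapted. So $\omega$ is lc over $B'$ if
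it is lc over $B$. Moreover, the lc flags of $K'$ over $B'$ correspond to the pairs
formed by an lc flag $\bE$ of $K$ over $B$ and a residue field of
$\kappa(\bE)\otimes_BB'$. The residue of such a flag is that field, with the pullback
of $\Res_\bE\omega$.
\end{para}

\begin{para}\label{para:surface}
Let $E$ be a place of $K$ and $P$ a place of $\kappa(E)$. Choose a model on which $E$
is a divisor and $P$ has a centre of codimension two. Localize there and apply
resolution for excellent surfaces \cite{Lip78}. We get a two-dimensional regular
local ring $Q$ with fraction field $K$, essentially of finite type over $B$, and
parameters $x,y$, such that $E=\ord_x$, $\cO_P=Q/xQ$, and $\dv\omega$ is supported on
$xy=0$.
\end{para}

\begin{lemma}\label{lem:adj}
If $\omega$ is lc over $B$, then so is its residue along any lc flag.
\end{lemma}
\begin{proof}
Let $E$ in \ref{para:surface} be an lc place. Then $\omega$ is a unit times
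$y^b(\dlog x\wedge\dlog y\wedge\dlog z)^m$, where $z$ lifts a $p$-basis of
$\kappa(P)$. Thus $A_{\Res_E\omega}(P)=b/m=A_\omega(\ord_y)\ge0$.
\end{proof}

\begin{para}
For $M=\Z^r$ let $K[M]=K[u_1^{\pm1},\dots,u_r^{\pm1}]$, with its $M$-grading, and let
$K(M)$ be its fraction field. Put
\[\omega_M=\omega\wedge(\dlog u_1\wedge\dots\wedge\dlog u_r)^m.\]
Since $m$ is even, this does not change if the $u_i$ are replaced by other homogeneous
elements whose degrees form a basis of $M$. A valuation of $K(M)$ is
\emph{homogeneous} if its value on any element of $K[M]$ is the minimum of its values
on the homogeneous components.
\end{para}

\begin{lemma}\label{lem:torus}
Let $W$ be a homogeneous place of $K(M)$, and let $M_0\subset M$ be the group of
degrees of the homogeneous elements of value $0$. Then $W$ is an lc place of
$\omega_M$ if and only if $W|_K$ is trivial or a multiple of an lc place of $\omega$.
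In that case let $\mathbf P$ be the corresponding lc flag of length $0$ or $1$. Then
\[\kappa(W)=\kappa(\mathbf P)(M_0),\qquad \Res_W\omega_M=(\Res_{\mathbf P}\omega)_{M_0}.\]
\end{lemma}
\begin{proof}
By Abhyankar's inequality $W|_K$ is trivial or a multiple of a place. Let $\kappa$ be
its residue field, and let $z$ lift a $p$-basis of $\kappa$. Let $G$ be the free
abelian group generated by the $u_i$ and, in the second case, by a uniformizer of
$W|_K$. Then $W(G)=\Z$. Choose a basis $\gamma_0,\gamma_1,\dots$ of $G$ with
$W(\gamma_0)=1$ and $W(\gamma_i)=0$ for $i>0$. The degrees of the $\gamma_i$ with
$i>0$ form a basis of $M_0$, and $\kappa(W)$ is purely transcendental over $\kappa$ on
their residues. So $\dlog\gamma\wedge\dlog z$ is adapted to $W$. Up to sign, this form
is independent of the basis of $G$. The assertions follow.
\end{proof}

We use the theorem of Izumi and Rees \cite{Ree89,HS01} in the following form. If
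$v_1,v_2$ are divisorial valuations centred at the maximal ideal of an excellent
normal local domain, then $v_2\le Cv_1$ on that domain for some constant $C$.

\begin{lemma}\label{lem:izumi}
Let $B$ be henselian local, $X$ a normal projective model of $K$ over $B$, and $H$ an
effective Cartier divisor on $X$. Let $E_1,E_2$ be places and $g\in K^\times$. There is
a constant $C$ such that $E_2(g')\le CN$ for all $N\ge1$ and all $g'\in H^0(X,NH)$
with $E_1(g'/g^N-1)>0$.
\end{lemma}
\begin{proof}
We may enlarge $H$ and assume that it is ample. The ring $S=\bigoplus_jH^0(X,jH)u^j$
is normal and of finite type over $B$. Its degree zero part is local, because $B$ is
henselian.

If $E_i$ is centred at the closed point of $B$, put $Q_i=\cO_{E_i}$. Otherwise choose a
place of $\kappa(E_i)$ centred there, and let $Q_i$ be the ring from
\ref{para:surface}. The order function $F_i$ of the maximal ideal of $Q_i$ is a place
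centred at the closed point of $B$. Choose $h_i\in K^\times$ with
$h_i^NH^0(X,NH)\subset Q_i$ for all $N$.

Let $E_1=\ord_x$ on $Q_1$, and write $h_1^Ng'=x^jf$ with $f\in Q_1\setminus xQ_1$.
Both $j$ and the class of $f$ modulo $x$ are the same as for $(h_1g)^N$. Hence $j$ and
the order of this class are linear in $N$, and so $F_1(g')\le C_1N$. Extend $F_i$
homogeneously to $K(u)$, giving $u$ a large integer value. We get divisorial
valuations centred at the homogeneous maximal ideal of $S$. Applying the theorem of
Izumi and Rees to $g'u^N$ gives $F_2(g')\le C_2N$. Finally,
$E_2(h_2^Ng')\le F_2(h_2^Ng')$.
\end{proof}

\section{A comparison theorem for log discrepancies}

The valuations constructed in the next section are at first only real valuations. The
following theorem lets us apply the lc condition to them without a resolution.

\begin{thm}\label{thm:real}
If $\omega$ is lc over $B$, then $A_\omega(W)\ge0$ for every valuation $W$ over $B$.
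\end{thm}
\begin{proof}
Suppose that $A_\omega(W)<0$. The local ring at the centre of $W$ on a projective
model is ind-\'etale over a local ring $\Lambda_\fq$, where $\Lambda$ is a finitely
generated domain and $\omega$ is defined over $\Frac\Lambda$. Restricting $W$ to
$\Frac\Lambda$ does not increase $A_\omega$. A place centred at $\fq$ lifts to a place
of $K$ with the same log discrepancy. So we may assume $K=\Frac\Lambda$, and we must
find a place centred at $\fq$ with negative log discrepancy.

\smallskip\noindent\emph{Step 1: Taylor series.}
Put $\delta=-A_\omega(W)$ and choose $\varepsilon>0$ with $2n^2p\varepsilon<\delta$.
Choose $\theta=\dlog z_1\wedge\dots\wedge\dlog z_n$ such that $\omega=a\theta^m$ with
$W(a)>-m(\delta+\varepsilon)$. Then $W(\theta'/\theta)\ge-\varepsilon$ for every
logarithmic form $\theta'$. Let $\partial_i=z_i\,\partial/\partial z_i$. Replacing
$z_i$ by $h$ in $\theta$ shows that $W(\partial_ih)\ge W(h)-\varepsilon$ for all
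$h\in K$. Write
\begin{equation}\label{eq:expand}
h=\sum_{\beta\in[0,q)^n}h_\beta^qz^\beta .
\end{equation}
For $q=p$ the projection to the term with index $\beta$ is
$\prod_i\big(1-(\partial_i-\beta_i)^{p-1}\big)$. By induction on $e$ we get
\begin{equation}\label{eq:estimate}
W(h_\beta^qz^\beta)\ge W(h)-n(q-1)\varepsilon .
\end{equation}

Let $K'=K(\rho)$, with the Gauss extension of $W$ for which $W(\rho)=2np\varepsilon$.
Let $\sigma\colon K\to K'[[y_1,\dots,y_n]]$ be the homomorphism with
$\sigma(z_i)=z_i(1+\rho y_i)$ which is the identity modulo $(y_1,\dots,y_n)$. Modulo
$(y_1^q,\dots,y_n^q)$ we have $\sigma(h)=\sum h_\beta^qz^\beta(1+\rho y)^\beta$. For
$\alpha\ne0$ take $q$ with $|\alpha|<q\le p|\alpha|$. By \eqref{eq:estimate}, the
coefficient of $y^\alpha$ in $\sigma(h)/h$ has value at least $np\varepsilon|\alpha|$.

Thus $\sigma$ maps $K$ into the completion of $K'(y)$ for the Gauss valuation with
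$W(y_i)=0$, and $W(\sigma(h)/h-1)>0$ for all $h\neq0$. The image is separable
algebraic over $K'(y)$, so it lies in the henselization.

\smallskip\noindent\emph{Step 2: approximation.}
Since $W(a)\le-m\delta$, the element $b=a^{-1}\rho^{-nm}$ has positive value. Let
$\cO$ run through the normal local rings essentially of finite type over $\F_p$ which
have fraction field $K'$, contain $\Lambda$, $\rho$ and $b$, and are dominated by $W$.
The valuation ring of $K'(y)$ is the directed union of the rings
$\cO(y)=\cO[y]_{\fm_\cO\cO[y]}$, and henselization commutes with directed unions.
Hence there are such an $\cO$ and a local essentially \'etale extension $Q$ of
$\cO(y)$, inside the henselization, with
\[\sigma(h)/h\in1+\fm_Q\]
for $h=a$ and for $h$ in a finite set of non-zero generators of $\Lambda$.

Choose a place $E'$ of $K'$ dominating $\cO$. Its Gauss extension to $K'(y)$ has an
unramified extension $E''$ to $\Frac Q$ which dominates $Q$. Put $E=E''\circ\sigma$.
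Since $\sigma$ is the identity on $\Lambda$ modulo $\fm_Q$, the centre of $E$ is $\fq$.
Also $E(a)=E'(a)$.

The derivations $\partial/\partial y_i$ preserve $\cO_{E''}$ and kill a uniformizer.
So for any logarithmic form $\theta'$ of $K$, the pullback $\sigma^*\theta'$ in
$\Omega^n_{\Frac Q/K'}$ lies in $\cO_{E''}\,dy_1\wedge\dots\wedge dy_n$. On the other
hand, $\sigma^*\theta$ is a unit times $\rho^n\,dy_1\wedge\dots\wedge dy_n$. Hence
$E(\theta'/\theta)\ge-nE'(\rho)$, and
\[E(\omega/\theta'^m)\le E'(a)+nmE'(\rho)=-E'(b)<0 .\]
So $A_\omega(E)<0$. In particular $E$ is non-trivial. As the restriction of a place to
a subfield, it is a multiple of a place.
\end{proof}

\begin{corollary}\label{cor:torus}
If $\omega$ is lc over $B$, then so is $\omega_M$.
\end{corollary}
\begin{proof}
By definition $A_{\omega_M}(W)\ge A_\omega(W|_K)$.
\end{proof}

\section{The Cartier operator on Rees algebras}

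\begin{para}\label{para:cartier}
For $\theta=\dlog z_1\wedge\dots\wedge\dlog z_n$ and $h$ as in \eqref{eq:expand}, put
$\phi^e_\theta(h)=h_0$. The $e$-th iterate of the Cartier operator sends $h\theta$ to
$\phi_\theta^e(h)\theta$. So if $\theta'=b\theta$ is another logarithmic form, then
$\phi^e_{\theta'}(h)=b^{-1}\phi^e_\theta(bh)$. For $\omega=a\theta^m$ put
\[\psi^e_\theta(h)=\phi^e_\theta\big(a^{-\lfloor q/m\rfloor}h\big).\]
This map is additive and satisfies $\psi_\theta^e(x^qh)=x\psi_\theta^e(h)$. Moreover
\begin{equation}\label{eq:change}
\psi^e_{\theta'}(h)=\psi^e_\theta(b^{r}h),\qquad r=1-q+m\lfloor q/m\rfloor\in(1-m,1].
\end{equation}

Let $T$ be a subring of $K$ with fraction field $K$, and let $0\ne t\in T$. We say that
\emph{$\omega$ contracts $T$ into $tT$} if there is $c\in K^\times$ such that
\[\psi^e_\theta(cT)\subset tT\qquad\text{for all }e\gg0 .\]
We may replace $c$ by any non-zero element of $cT$. Since $r$ in \eqref{eq:change} is
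bounded, the condition does not depend on $\theta$. It passes to localizations of $T$.

If $\theta$ is adapted to a place $E$, then $E(h)=\min_\beta(qE(h_\beta)+\beta_1)$.
Hence $\phi^e_\theta(\fm_E^j)=\fm_E^{\lceil j/q\rceil}$ for $j\in\Z$. It follows that
$\omega$ contracts $\cO_E$ into $\fm_E$ if and only if $A_\omega(E)\le0$, and into
$\cO_E$ if and only if $A_\omega(E)\le1$. If $E$ is an lc place, then $\psi_\theta^e$
induces on $\kappa(E)$ the corresponding map for $\Res_E\omega$.
\end{para}

In the next proposition $T$ need not be noetherian. The proof uses the standard
procedure for making an element multiplicative for a seminorm \cite[1.3.2]{BGR}, and
the observation of Datta--Smith \cite{DS18} that a non-zero $p^{-e}$-linear map forces
finiteness of Frobenius.

\begin{prop}\label{prop:key}
Let $\omega$ be lc over $B$. Let $T\subset K$ be a $B$-subalgebra with fraction field
$K$, and let $0\neq t\in T$. Assume:
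\begin{enumerate}[label=(\arabic*)]
\item $\omega$ contracts $T$ into $tT$;
\item for every non-zero $h\in T$ there is an integer $C$ with $h^N\notin t^{CN}T$ for
all $N\ge1$.
\end{enumerate}
Then there is a prime $\fp\subset T$ such that $T_\fp$ is the valuation ring of an lc
place with uniformizer $t$.
\end{prop}
\begin{proof}
Choose a $p$-basis $z$ in $T$, write $\omega=a\theta^m$, and let $c$ be as in
\ref{para:cartier}. Throughout, $e$ is large enough for $\psi^e_\theta(cT)\subset tT$
to hold, and $q\geq4$. Choose $0\ne d\in T$ with $d/c\in T$ and $da\in T$. Put
\[\psi_e(x)=\psi^e_\theta(d^2x),\qquad g_0=d\,z_1\cdots z_n .\]
Then
\begin{equation}\label{eq:a}
d\,\phi^e_\theta(x)=\psi_e\big(d^{q-2}a^{\lfloor q/m\rfloor}x\big)\in\psi_e(xT).
\end{equation}
For $x\in T[1/t]$ let $w(x)=\lim_N\frac1N\max\{j\mid x^N\in t^jT\}$. By (2) this is
finite for $x\ne0$, and $w(1)=0$. If $w(x)>0$, then $x^q\in T$ for large $q$, so
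$dx=d\,\phi_\theta^e(x^q)\in T$ by \eqref{eq:a}. Therefore
\begin{equation}\label{eq:b}
w(x)>0\ \Longrightarrow\ \psi_e(x)\in tT .
\end{equation}

Let $\cN$ be the set of functions $\mu\colon T[1/t]\to\R\cup\{\infty\}$ with
$\mu\ge w$ and $\mu(1)=0$ which satisfy
\[\mu(x+y)\ge\min(\mu(x),\mu(y)),\qquad\mu(xy)\ge\mu(x)+\mu(y),\qquad\mu(x^N)=N\mu(x),\]
and
\begin{equation}\label{eq:c}
\mu(x)>0\ \Longrightarrow\ \mu(\psi_e(x))\ge1 .
\end{equation}
Then $w\in\cN$. Every $\mu\in\cN$ satisfies $\mu(tx)=\mu(x)+1$, and $\cN$ is closed
under suprema of chains. For $\mu\in\cN$ and $g$ with $\mu(g)<\infty$, consider the
increasing limit
\[\mu_g(x)=\lim_N\big(\mu(g^Nx)-N\mu(g)\big).\]
Then $\mu_g\ge\mu$ and $\mu_g(gx)=\mu(g)+\mu_g(x)$. We claim that $\mu_g\in\cN$. Only
\eqref{eq:c} needs an argument. If $\mu_g(x)>0$, then
$\mu(g^{qN}x)>q\lfloor N\mu(g)\rfloor$ for large $N$, and hence
\begin{equation}\label{eq:d}
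\mu\big(g^N\psi_e(x)\big)\ge1+\lfloor N\mu(g)\rfloor .
\end{equation}
The fractional parts of $N\mu(g)$ have limit inferior $0$, so
$\mu_g(\psi_e(x))\geq1$.

\smallskip\noindent\emph{Step 1. If $W\in\cN$ satisfies $W(xy)=W(x)+W(y)$ for all
$x,y$, and $W(g_0)<\infty$, then $W$ is an lc place with uniformizer $t$.}

Let $\fq=\{W=\infty\}$. Applying \eqref{eq:c} to the elements $t^{-qj}x$ gives
$\psi_e(\fq)\subset\fq$. So $d\,\phi^e_\theta(\fq)\subset\fq$ by \eqref{eq:a}. Suppose
$\fq\ne0$. Since $K$ is algebraic over $\F_p(z)$, the ideal $\fq$ contains a non-zero
polynomial $f\in\F_p[z]$. If $z^\beta$ occurs in $f$ and $q>\deg f$, then
$\phi_\theta^e\big((z_1\cdots z_n)^qz^{-\beta}f\big)$ is a non-zero constant times
$z_1\cdots z_n$. This gives $g_0\in\fq$, a contradiction. So $W$ extends to a
valuation of $K$ over $B$. Property \eqref{eq:c} holds for all $x\in K$: use the
computation \eqref{eq:d} with $g$ a denominator of $x$.

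Let $y\in K^\times$ with $W(y)>0$. By Theorem \ref{thm:real} we can write
$\omega=a'\theta'^m$ with $\theta'=b\theta$ logarithmic and $W(a')>-mW(y)/2$. By
\eqref{eq:change},
\begin{equation}\label{eq:e}
y=\psi_e(x_e),\qquad x_e=d^{-2}b^{r}a'^{\lfloor q/m\rfloor}y^q,\qquad
W(x_e)\to\infty\ \text{ as } e\to\infty .
\end{equation}
Now \eqref{eq:c} gives $W(y)\ge1$. So $W$ is discrete with uniformizer $t$.

The map $x\mapsto(\psi_e(tz^\beta x)^q)_{\beta\in[0,q)^n}$ embeds $\cO_W$ in a finite
free $\cO_W^q$-module. So $\cO_W$ is finite over $\cO_W^q$, and
$[\kappa(W):\kappa(W)^q]=q^{n-1}$. Hence $\kappa(W)$ has transcendence degree $n-1$,
and $W$ is a place. By \eqref{eq:c}, $\omega$ contracts $\cO_W$ into $\fm_W$. So $W$
is an lc place.

\smallskip\noindent\emph{Step 2. We have $w(h)\in\Z$ for all non-zero
$h\in g_0T[1/t]$.}

Consider the $\mu\in\cN$ with $\mu(hx)=w(h)+\mu(x)$ for all $x$. One of them is $w_h$,
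and by Zorn's lemma there is a maximal one, $W$. Then $W_g=W$ whenever $W(g)<\infty$,
so $W(xy)=W(x)+W(y)$ for all $x,y$. By Step 1, $w(h)=W(h)\in\Z$.

\smallskip\noindent\emph{Step 3. Construction of $\fp$.}

By Step 2, $\mu=w_{g_0}$ takes values in $\Z\cup\{\infty\}$. Put $T^+=\{\mu\ge0\}$ and
$g_1=t^{-w(g_0)}g_0$. The ring $T^+/tT^+$ is non-zero and reduced, and $g_1$ is not a
zero divisor in it. Let $\fP$ be a prime of $T^+$ minimal over $t$. Then
$g_1\notin\fP$, and $t$ generates the maximal ideal of $T^+_\fP$. Let $W$ be the
$t$-adic order of this local ring. If $W(x)>0$, then $\mu(s^qx)>0$ for some
$s\in T^+\setminus\fP$, and so $\mu(s\psi_e(x))\ge1$. Thus $W\in\cN$. By Step 1, $W$ is
an lc place and $\cO_W=T^+_\fP$.

It remains to show that $\cO_W=T_\fp$ for $\fp=T\cap\fm_W$. By \eqref{eq:e} we can
write $t=\psi_e(ty)$ for some $e$ and some $y\in\cO_W$. Given $x\in\cO_W$, choose
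$s\in T^+\setminus\fP$ with $sx,sy\in T^+$. After multiplying $s$ by a power of $g_1$,
Step 2 allows us to assume that $w$ is non-negative on $s$, $sx$ and $sy$. Then
\eqref{eq:b} gives
\[s^2xt=\psi_e(s^{2q}x^qty)\in tT .\]
So $s^2x\in T$, and in the same way $s^2\in T$. As $W(s)=0$, we get $x\in T_\fp$.
\end{proof}

Effectivity of the boundary is lost when one restricts to an exceptional divisor. The
following substitute is preserved.

\begin{defn}\label{def:adm}
A pluriform $\omega$ is \emph{admissible} over $B$ if there are $M=\Z^r$ and a graded
$B$-subalgebra $S=\bigoplus_\lambda S_\lambda u^\lambda\subset K[M]$ with fraction field
$K(M)$ such that:
\begin{enumerate}[label=(\alph*)]
\item $\omega_M$ contracts $S$ into $S$;
\item there are a normal projective model $X$ of $K$ over $B$ and an effective Cartier
divisor $H$ with $S_\lambda\subset H^0(X,|\lambda|H)$ for all $\lambda$, where
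$|\lambda|=\sum|\lambda_i|$.
\end{enumerate}
\end{defn}

\begin{lemma}\label{lem:adm}
If $\dv\omega\le0$ on a normal projective model $X$, then $\omega$ is admissible.
\end{lemma}
\begin{proof}
Fix $\theta$. Every prime divisor $E\subset X$ has $A_\omega(E)\le1$. So there is
$n_E\ge0$ with $\psi^e_\theta(\fm_E^{n_E})\subset\cO_E$ for $e\gg0$. For almost all $E$
this holds with $n_E=0$ and for all $e$, because $a$ is a unit and $z$ is a $p$-basis
of $\cO_E$. Take $H$ ample and effective, and $S=\bigoplus_{j\geq0}H^0(X,jH)u^j$. Take
$c=c_0u^l$, where $c_0$ is a non-zero section of $lH$ vanishing along $\sum n_EE$. The
map attached to $\theta\wedge\dlog u$ sends $hu^j$ to $\psi^e_\theta(h)u^{j/q}$ if
$q\mid j$, and to $0$ otherwise. So it maps $cS$ into $S$, as one checks at each prime
divisor of $X$.
\end{proof}

\begin{prop}\label{prop:link}
Let $B$ be henselian local, and let $\omega$ be lc and admissible over $B$. Let
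$E_1,E_2$ be lc places and put $\omega_i=\Res_{E_i}\omega$.
\begin{enumerate}[label=(\arabic*)]
\item Each $\omega_i$ is lc and admissible over $B$.
\item There are lc flags of $\omega_1$ and $\omega_2$, of length at most one, with
isomorphic residues.
\end{enumerate}
\end{prop}
\begin{proof}
Take $S\subset K[M]$ as in Definition \ref{def:adm}. Put $M'=M\oplus\Z^2$, with new
variables $t_1,t_2$. Let $W_i$ be the homogeneous extension of $E_i$ to $K(M')$ with
$W_i(u^\lambda)=0$ and $W_i(t_j)=\delta_{ij}$. By Lemma \ref{lem:torus} it is an lc
place of $\omega_{M'}$, with residue $\big(\kappa(E_i)(M'),(\omega_i)_{M'}\big)$.
Consider the graded ring
\[T=S[t_1^{\pm1},t_2^{\pm1}]\cap\cO_{W_1}\cap\cO_{W_2}.\]
Its fraction field is $K(M')$. The ideal $t_iT=T\cap\fm_{W_i}$ is prime, and the
localization of $T$ at it is $\cO_{W_i}$. The pluriform $\omega_{M'}$ contracts
$S[t_1^{\pm1},t_2^{\pm1}]$ into itself, and $\cO_{W_i}$ into $\fm_{W_i}$. Hence it
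contracts $T$ into $t_1t_2T$.

Take $\theta$ adapted to $W_1$ and $0\neq c\in T$ with
$\psi^e_\theta(cT)\subset t_1t_2T$. Write $c=t_1^jc'$ with $c'\in T\setminus t_1T$. For
large $e$,
\[t_1\psi^e_\theta(c'T)=\psi^e_\theta(t_1^qc'T)\subset t_1t_2T .\]
Divide by $t_1$ and reduce modulo $t_1$. We find that $(\omega_1)_{M'}$ contracts
$\overline T=T/t_1T$ into $t_2\overline T$.

(1) By symmetry and Lemma \ref{lem:adj}, it suffices to check Definition
\ref{def:adm}(b) for $\overline T$. We may assume that $E_1$ is a divisor on $X$. Let
$x$ be a uniformizer of $E_1$. Choose an effective Cartier divisor $H'$ not containing
$E_1$, with $H'\ge H$ and $H'\ge\pm\dv x$ away from $E_1$. The coefficients of
$u^\lambda(t_1/x)^it_2^j$ in $\overline T$ are the residues of the $gx^i$ with
$g\in S_\lambda$ and $E_1(gx^i)\geq0$. These elements lie in
$H^0(X,(|\lambda|+|i|)H')$. Restricting $H'$ to the normalization of $E_1$ gives (b).

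(2) We apply Proposition \ref{prop:key} to $\overline T$ and $t_2$. The pluriform
$(\omega_1)_{M'}$ is lc by Corollary \ref{cor:torus}. By passing to a leading
homogeneous component, it is enough to check the second hypothesis for a homogeneous
element $h\ne0$. Let $h$ be the class of $gu^\lambda t_1^it_2^j$. If
$h^N\in t_2^l\overline T$, there is $g'\in S_{N\lambda}$ with $E_1(g'/g^N-1)>0$ and
$E_2(g')+Nj\ge l$. By Lemma \ref{lem:izumi}, $l$ is at most a constant times $N$.

We obtain a prime $\fp\subset T$ such that, for $Q=T_\fp$, the ring $Q/t_1Q$ is the
valuation ring of an lc place $V_1$ of $(\omega_1)_{M'}$, with uniformizer $t_2$. Thus
$\fm_Q=(t_1,t_2)$. The domain $Q/t_2Q$ has a principal maximal ideal. It has dimension
one, because the transcendence degrees of its fraction field and its residue field
differ by one. So it is the valuation ring of a place $V_2$ of $\kappa(W_2)$.

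Next we compare the residues. Since $t_1,t_2$ is a regular sequence, the completion
$\widehat Q$ is a regular local ring of dimension two. The kernel $J$ of
$Q\to\widehat Q$ lies in $t_1Q$, since $Q/t_1Q$ is noetherian. As $\widehat Q$ is a
domain, $J=t_1J$. So $J=0$, because $Q\subset\cO_{W_1}$.

Let $z\subset Q$ lift a $p$-basis of $\kappa(\fp)$, and put $\mathbf x=(t_1,t_2,z)$.
Up to sign, $\theta=\dlog\mathbf x$ is adapted to both $W_1$ and $W_2$. Write
$\omega_{M'}=a\theta^m$. For a suitable $c\ne0$ and all large $e$, the element
$b=ca^{-\lfloor q/m\rfloor}$ satisfies $\phi^e_\theta(bQ)\subset t_1t_2Q$. Hence
\[b=\sum_{0\le\gamma_i<q}\phi^e_\theta(b\mathbf x^\gamma)^q\,\mathbf x^{-\gamma}\in Q .\]
Since $\widehat Q$ is factorial and $e$ is arbitrarily large, $a^{-1}\in\widehat Q$.
Its image in $\widehat Q/t_i\widehat Q$ is its residue at $W_i$. For $i=1$ this is a
unit, because $V_1$ is an lc place. So $a\in\widehat Q^\times$. It follows that $V_2$
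is an lc place too, and that on $\kappa(\fp)$
\begin{equation}\label{eq:double}
\Res_{V_1}(\omega_1)_{M'}=\bar a\,(\dlog\bar z)^m=\Res_{V_2}(\omega_2)_{M'} .
\end{equation}

Finally we remove the grading. The prime $\fp$ is minimal over $(t_1,t_2)$, so it is
homogeneous. A homogeneous element of $\cO_{V_i}$ is a fraction of elements of
$T/t_iT$ with denominator outside $\fp$. By taking homogeneous components we may choose
both homogeneous. So its residue is homogeneous of the same degree in the ring $G$
obtained from $T/\fp$ by inverting all non-zero homogeneous elements. Residues of
different degrees cannot cancel, so $V_i$ is homogeneous. Lemma \ref{lem:torus} gives
an lc flag $\mathbf P_i$ of $\omega_i$ with $G=\kappa(\mathbf P_i)[M_0]$. Here $M_0$ is
the group of degrees of $G$, and $\kappa(\mathbf P_i)$ is its degree zero part. Neither
depends on $i$. By \eqref{eq:double},
$(\Res_{\mathbf P_1}\omega_1)_{M_0}=(\Res_{\mathbf P_2}\omega_2)_{M_0}$, and hence
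$\Res_{\mathbf P_1}\omega_1=\Res_{\mathbf P_2}\omega_2$.
\end{proof}

\begin{thm}\label{thm:source}
Let $B$ be henselian local, and let $\omega$ be lc and admissible over $B$. Then any
two sources of $\omega$ over $B$ are isomorphic.
\end{thm}
\begin{proof}
We use induction on the transcendence degree of $K$. If $\omega$ has no lc place, there
is nothing to prove. Otherwise the two flags begin with places $E_1$ and $E_2$. By
Proposition \ref{prop:link}(1) and induction, each $\Res_{E_i}\omega$ has only one
source up to isomorphism. By Proposition \ref{prop:link}(2), they have a source in
common.
\end{proof}

\section{Proofs of the main theorems}

\begin{para}\label{para:setup}
Let $(X,D+\Delta)$ and $\tau$ be as in Theorem \ref{thm:C}. Choose an even $m$ such that
$L=\omega_X^{[m]}(mD+m\Delta)$ is a globally generated line bundle and $R$ is generated
in degree one over $R_0$. By the definition of the different \cite[\S4.1]{Kol13}, the
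residue identifies $L|_{D^n}$ with $\omega^{[m]}_{D^n}(m\Diff_{D^n}\Delta)$. So $\tau$
acts on $R'=\bigoplus_jH^0(D^n,L^j)$. The restriction map $\pi^*\colon R\to R'$ is
finite.

Put $Y=\Proj R$ and $Z=\Proj R'$. Let $U\subset\Spec R$ and $U'\subset\Spec R'$ be the
complements of the vertices. Then $U\to Y$ is a $\mathbb G_m$-torsor and
$U'=Z\times_YU$. We consider the equivalence relation on the geometric points of
$\Spec R$ generated by $\pi(\zeta)\sim\pi(\tau\zeta)$, where $\zeta$ is a geometric
point of $\Spec R'$.

All these data, including the irreducible components and the log resolution in the
second case of (H), descend to a finitely generated field $k_0\subset k$. In the first
case of (H), $k_0$ is finite. The formation of $R^\tau$ commutes with field extensions,
so until the end of the proof of Theorem \ref{thm:C} we work over $k_0$. We fix a
logarithmic form of $k_0$, and use it to identify pluricanonical forms relative to
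$k_0$ with pluriforms in the sense of \ref{para:forms}.
\end{para}

\begin{lemma}\label{lem:vertical}
Let $s\in R_1$, and let $\Lambda$ be a finitely generated ring with fraction field
$k_0$. There is a non-zero $c\in\Lambda$ such that $cs$ is lc over $\Lambda$ on every
component of $X$ on which $s\neq0$.
\end{lemma}
\begin{proof}
If $k_0$ is finite, then $\Lambda=k_0$. Since $k/k_0$ is separable algebraic, the pair
is lc over $k_0$, and we can take $c=1$.

Otherwise consider one component of the log resolution. There $s$ has poles of order at
most $m$ along a simple normal crossings divisor. So there are a finite open cover and
logarithmic forms $\theta_j$ such that $a_j=s/\theta_j^m$ is regular on the $j$-th open
set. Every valuation ring of the function field which contains $k_0$, of any rank,
contains some $a_j$. Hence the $a_j^{-1}$ generate the unit ideal of
$k_0[a_1^{-1},a_2^{-1},\dots]$. Clearing denominators, we find a non-zero
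$c\in\Lambda$ in the ideal which they generate in $\Lambda[a_1^{-1},a_2^{-1},\dots]$.

Let $E$ be a place over $\Lambda$. Either $E(a_j)\ge0$ for some $j$, or
$E(c)\ge\min_jE(a_j^{-1})$. In both cases $E(ca_j)\ge0$ for some $j$, so
$A_{cs}(E)\geq0$.
\end{proof}

\begin{para}\label{para:minimal}
Let $y\in Y$, and let $s\in R_1$ be non-zero at $y$. Let $B$ be a henselian local
ind-\'etale extension of $\cO_{Y,y}$. The scheme $X\times_Y\Spec B$ is normal with ring
of functions $B$, so it is integral. On it $\dv s=-m(D+\Delta)$. By Lemmas
\ref{lem:vertical} and \ref{lem:adm}, $s$ is lc and admissible over $B$. Thus Theorem
\ref{thm:source} applies. The lc flags do not depend on the choice of $s$.

A \emph{minimal flag of $X$ with centre $y$} is an lc flag $\bE$ of $s$ over
$\cO_{Y,y}$ whose residue is a source, and for which $\cO_{Y,y}\to\kappa(\bE)$ factors
through $k_0(y)$. For $s'\in R_1$ put $\Res_\bE s'=(s'/s)(y)\Res_\bE s$.

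We define minimal flags of $D^n$ with centre $z\in Z$ in the same way. They are permuted
by $\tau$, compatibly with residues. If $z$ lies over $y$, then $k_0(z)$ is finite over
$k_0(y)$. So a minimal flag of $D^n$ with centre $z$, preceded by the corresponding
component of $D$, is a minimal flag of $X$ with centre $y$.
\end{para}

The next lemma plays the role of the Galois property of springs in
\cite[\S4.5]{Kol13}.

\begin{lemma}\label{lem:galois}
Let $\bE$ be a minimal flag of $X$ with centre $y$. Let $z\in Z$ lie over $y$, and let
$j$ be a $k_0(y)$-embedding of $k_0(z)$ into an algebraic closure of $\kappa(\bE)$.
Then there are a minimal flag $\bE'$ of $D^n$ with centre $z$ and an isomorphism
$\alpha\colon\kappa(\bE')\to\kappa(\bE)$ extending $j$, such that
\[\alpha(\Res_{\bE'}\pi^*s)=\Res_\bE s\qquad\text{for all }s\in R_1 .\]
\end{lemma}
\begin{proof}
Let $B=\cO_{Y,y}^h$. By \ref{para:bc}, $\kappa(\bE)$ is a source over $B$. The ring
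$\cO^h_{Z,z}$ is finite over $B$, and $D^n\times_Z\Spec\cO^h_{Z,z}$ is the normalization
of a component of $D\times_Y\Spec B$. Extend this lc place to a flag whose residue is a
source. By Theorem \ref{thm:source} this source is isomorphic to $\kappa(\bE)$, so it
is killed by $\fm_B$. By \ref{para:bc} the flag comes from a minimal flag $\bE'$ of
$D^n$ with centre $z$, and $\kappa(\bE')\simeq\kappa(\bE)$ over $k_0(y)$.

Let $F$ and $F'$ be the separable closures of $k_0(y)$ in $\kappa(\bE)$ and
$\kappa(\bE')$. They have the same finite degree. Extend the restriction of $j$ to
$k_0(z)\cap F'$ to an embedding $j'$ of $F'$. Let $B'$ be the finite \'etale local
$B$-algebra with residue field $F'$. By \ref{para:bc}, both $\kappa(\bE')$ and the
compositum $\kappa(\bE)j'(F')$ are sources over $B'$. Theorem \ref{thm:source} gives
an isomorphism
\[\alpha\colon\kappa(\bE')\to\kappa(\bE)j'(F')\]
which extends $j'$ and respects residues. So $j'(F')$ is the separable closure of
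$k_0(y)$ in the compositum. It contains $F$, and by degrees it equals $F$. Hence the
compositum is $\kappa(\bE)$. Finally, $\alpha$ extends $j$ because $k_0(z)$ is purely
inseparable over $k_0(z)\cap F'$.
\end{proof}

\begin{prop}\label{prop:finite}
Every equivalence class of geometric points of $U$ is finite.
\end{prop}
\begin{proof}
The relation is compatible with the action of $\mathbb G_m$ and with extensions of
algebraically closed fields. So the cardinality of the class of a point depends only on
its image $y\in Y$.

\smallskip\noindent\emph{Step 1. Assume that $y$ is the centre of a minimal flag
$\bE_0$.}

Put $\kappa=\kappa(\bE_0)$, which is a finitely generated field, and fix a logarithmic
form $\theta$ of $\kappa$. Call $\xi\in U(\overline\kappa)$ \emph{special} if there are
a minimal flag $\bE$ of $X$ and a $k_0$-isomorphism $\alpha\colon\kappa(\bE)\to\kappa$
with
\[s(\xi)\,\theta^m=\alpha(\Res_\bE s)\qquad\text{for all }s\in R_1 .\]
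Special points are $\kappa$-rational, and $\bE_0$ defines a special point $\xi_0$ over
$y$.

Let $\xi$ be special, and let $\pi(\zeta)=\xi$. The point $\zeta$ gives a point
$z\in Z$ and an embedding $k_0(z)\to\overline\kappa$. By Lemma \ref{lem:galois} there
are a minimal flag $\bE'$ of $D^n$ with centre $z$ and an isomorphism
$\alpha'\colon\kappa(\bE')\to\kappa$, extending this embedding, such that
\[s'(\zeta)\,\theta^m=\alpha'(\Res_{\bE'}s')\]
for $s'\in\pi^*R_1$. The formula then holds for all $s'\in R'_1$, because
$s'/\pi^*s\in\cO_{Z,z}$ for suitable $s\in R_1$. Applying it to the sections
$\tau^*\pi^*s$ shows that $\pi(\tau\zeta)$ is special, with flag $\tau\bE'$. So all
points equivalent to $\xi_0$ are special.

Let $s_1,\dots,s_l$ be a basis of $R_1$, and let $\mathcal V$ be a normal projective
model of $\kappa$ over $\F_p$. We bound the poles on $\mathcal V$ of the functions
$s_i(\xi)$, for $\xi\sim\xi_0$.

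Since $\pi^*$ is finite, there is a finitely generated subring $\Lambda_0\subset k_0$
such that each $\tau^*\pi^*s_i$ is integral over
$\Lambda_0[\pi^*s_1,\dots,\pi^*s_l]$. By induction along a chain joining $\xi_0$ to
$\xi$, each $s_i(\xi)$ is integral over $\Lambda_0[s_1(\xi_0),\dots,s_l(\xi_0)]$. So
the poles lie in a finite set of prime divisors which does not depend on $\xi$.

Let $P$ be one of these divisors. Choose a finitely generated ring
$\Lambda\subset\cO_P\cap k_0$ with fraction field $k_0$, and take $c$ as in Lemma
\ref{lem:vertical} for $s_i$. If $s_i(\xi)\ne0$, the flag attached to $\xi$ is an lc
flag of $cs_i$ over $\Lambda$. By Lemma \ref{lem:adj}, $c\,s_i(\xi)\theta^m$ is lc over
$\Lambda$. Hence
\[P\big(s_i(\xi)\big)\ge-P(c)-mA_{\theta^m}(P),\]
and the right-hand side does not depend on $\xi$.

Thus all $s_i(\xi)$ lie in $H^0(\mathcal V,\cO(G))$ for a single divisor $G$. This is a
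finite set, so the class of $\xi_0$ is finite.

\smallskip\noindent\emph{Step 2. The general case.}

For a strict henselization $B$ of a local ring of $Y$, let $\fq_B$ be the kernel of the
map from $B$ to a source. By Theorem \ref{thm:source} it does not depend on the source.
Its image $\eta\in Y$ is the centre of a minimal flag. Indeed, the flag descends by
\ref{para:bc}, and can then be continued to a source over $\cO_{Y,\eta}$.

Take $B$ at $y$. Let $V$ be a valuation ring, of any rank, which dominates $B/\fq_B$
and has algebraically closed fraction field. Call a point of $U(V)$ \emph{good} if the
induced local map from a strict henselization $B_1$ of $Y$ to $V$ has kernel
$\fq_{B_1}$. By construction there is a good point whose reduction lies over $y$. By
Step 1, the class of its generic point is finite.

It therefore suffices to prove the following. Let $\xi$ be good, and let $\bar\zeta$ be
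a point of $U'$ over its reduction. Then $\bar\zeta$ lifts to $\zeta\in U'(V)$ such that
$\pi(\zeta)=\xi$ and $\pi(\tau\zeta)$ is good.

Let $B_1$ be attached to $\xi$, and let $B'$ be the strict henselization of $Z$ at
$\bar\zeta$. It is a finite local $B_1$-algebra, with purely inseparable residue
extension. Let $\fq'$ be the kernel of the map from $B'$ to a source of $D^n$ over
$B'$. This is also a source of $X$ over $B_1$, so $\fq'$ lies over $\fq_{B_1}$. Hence
the injection $B_1/\fq_{B_1}\to V$ extends to an injection $B'/\fq'\to V$. This defines
a lift $\zeta$ of $\bar\zeta$ over $\xi$. Since $\tau$ carries sources of $D^n$ to
sources of $D^n$, and these are sources of $X$, the point $\pi(\tau\zeta)$ is good.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
There are finitely many vertices, and they are equivalent only to vertices. So all
classes in $\Spec R$ are finite by Proposition \ref{prop:finite}.

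Let $\Gamma_N\subset\Spec R\times\Spec R$ be the set of pairs joined by a chain of
length at most $N$. It is closed, and finite over both factors. The first projections
of the sets $\Gamma_{N+1}\setminus\Gamma_N$ form a decreasing sequence of constructible
sets with empty intersection. One of them is empty, because the constructible topology
is compact. For this $N$, the reduced scheme $\Gamma_N$ is a finite set-theoretic
equivalence relation.

By Koll\'ar's theorem \cite[Theorem 6]{Kol12}, such a relation on a scheme of finite
type over a field of characteristic $p$ has a geometric quotient. For an affine scheme
this says in particular that its ring is finite over the subring of invariant
functions. Here that subring is contained in $R^\tau$.
\end{proof}

\begin{para}\label{para:node}
We return to the field $k$. By Theorem \ref{thm:C}, the graded ring $R^\tau$ is finitely
generated, and $R^\tau_j$ generates $L^j$ for sufficiently divisible $j$.

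We recall the structure of a node $\eta$ in codimension one, see \cite[1.41,
\S5.1]{Kol13} and \cite{Pos21a}. The ring $F=\cO_{D,\eta}$ is a reduced quadratic
$k(\eta)$-algebra, and the local ring of the node is the preimage of
$k(\eta)\subset F$ in its normalization. If $F$ is \'etale, the gluing involution $\tau$
is its non-trivial automorphism. In that case the sections of the dualizing sheaf are
the forms with a simple pole along $D$ whose residue has trace zero. So the sections of
its even powers are the pluricanonical forms with logarithmic poles and
$\tau$-invariant residue. If $F$ is not \'etale, then $p=2$ and $F/k(\eta)$ is a purely
inseparable field extension.
\end{para}

\begin{proof}[Proof of Theorem \ref{thm:A}]
One implication is clear. Assume that $K_X+D+\Delta$ is semi-ample. Let $\tau$ be the
gluing involution on the components of $D^n$ over \'etale nodes, and the identity on
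the others. Choose $m$ such that, in addition, $L_0=\omega_{X_0}^{[m]}(m\Delta_0)$ is
invertible. Local generators of $L_0$ have $\tau$-invariant residues, so $\tau$
preserves the different, and Theorem \ref{thm:C} applies.

Let $s\in R^\tau_j$. At a node $\eta$ write $s=hs_0$, with $s_0$ a generator of $L_0^j$.
The image of $h$ in $F$ is $\tau$-invariant, so in both cases of \ref{para:node} the
image of $h^p$ lies in $k(\eta)$. Hence $s^p$ is a section of $L_0^{pj}$ outside a set
of codimension two. Since $X_0$ is $S_2$, it is a global section. For sufficiently
divisible $j$ these sections have no common zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Here $X=\Proj R$. Put $X_0=\Proj R^\tau$. By Theorem \ref{thm:C} we get a finite
surjection $\nu\colon X\to X_0$, and
\[\cO_{X_0}=\ker\big(\nu_*\cO_X\xrightarrow{\,1-\tau^*\,}\nu_*\cO_{D^n}\big).\]
This sheaf contains the ideal of $D$. So $\nu$ is the normalization, and it is an
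isomorphism away from $D$. The scheme $X_0$ is $S_2$, because $X$ is normal and
invariance can be tested at the generic points of $D$.

Let $\eta$ be a generic point of $\nu(D)$ and $F=\cO_{D,\eta}$. Then $\cO_{X_0,\eta}$ is
the preimage of $F^\tau$. By the assumption on $\tau$, the algebra $F$ is \'etale and
quadratic over the field $F^\tau$. So $\eta$ is a node, the conductor is $D$, and the
gluing involution is $\tau$.

Put $\Delta_0=\nu_*\Delta$. For sufficiently divisible $j$, the sheaf $\cO_{X_0}(j)$ is
an ample line bundle. Its local sections are the sections of $L^j$ with invariant
residue. By \ref{para:node} it agrees with $\omega_{X_0}^{[jm]}(jm\Delta_0)$ in
codimension one, and hence everywhere. So $K_{X_0}+\Delta_0$ is $\Q$-Cartier and ample,
and $(X_0,\Delta_0)$ is slc.

Finally, by \ref{para:node} and the $S_2$ property, any pair as in the theorem has
section ring $R^\tau$ for sufficiently divisible $m$. This proves uniqueness.
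\end{proof}

\end{document}
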